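\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\hth}{\hat{\theta}}
\newcommand{\bW}{\overline{W}}
\DeclareMathOperator{\Hm}{H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crl}{cr}

\begin{document}

\title[On the growth of closed geodesics on spheres]{On the growth of
  closed geodesics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We study the growth of the number of closed geodesics on a sphere of
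  dimension at least three. We show that every bumpy Riemannian metric
  has at least $cL\log L$ closed geodesics of length at most $L$,
  iterates included. As a consequence, the number $N(L)$ of
  geometrically distinct closed geodesics of length at most $L$
  satisfies $\limsup N(L)/L>0$. The proof rests on a strict form of the
  Smith inequality for the doubling of loops, which forces the homology
  of almost all length windows of a fixed width to grow at least
  logarithmically.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro+results}

\subsection{Introduction}
\label{sec:intro}
This paper concerns the rate at which the number $N(L)$ of
geometrically distinct closed geodesics of length at most $L$ on a
Riemannian sphere tends to infinity. We establish a lower bound which
holds for every bumpy metric in every dimension $n\geq 3$.

On the two-sphere the question is well understood. Every metric has
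infinitely many closed geodesics, \cite{Ba,Fr}, and by a theorem of
Hingston, \cite{Hi}, their number grows at least like $L/\log L$.
Recently Albach, \cite{Al}, has shown that the growth exponent is at
least two. In higher dimensions much less is known. For bumpy metrics
on simply connected manifolds, Gromov, \cite{Gr}, and Ballmann and
Ziller, \cite{BZ}, bound $N(L)$ from below in terms of the Betti numbers
of the free loop space. On a sphere these Betti numbers are bounded and
the estimates give no growth at all. A generic metric has infinitely
many closed geodesics, \cite{Ra}, and even exponentially many,
\cite{Co}, but these theorems do not apply to a given bumpy metric.

The existence of infinitely many closed geodesics for every metric on
$S^n$ was proved only this year in \cite{OAI}, and then extended to
other manifolds with finite fundamental group in \cite{CDZ1,CDZ2}.
These proofs start from the assumption that there are finitely many
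closed geodesics and do not give a rate. To the best of our knowledge,
no explicit unbounded lower bound on $N(L)$, valid for all bumpy metrics
on $S^n$, has been published for any $n\geq 3$.

Our main result is that $N(L)$ grows at least linearly on logarithmic
average. In particular, along a sequence of lengths it exceeds the prime
number rate $L/\log L$ by a logarithmic factor.

The main tool is the Smith inequality. The shift by half a period is an
involution of the space of loops of length less than $a$, and its fixed
points are the doubles of the loops of length less than $a/2$. Hence,
with coefficients in $\F=\Z/2\Z$, the former space has at least as much
homology as the latter. Inequalities of this type for iterated
Hamiltonian systems were proved in \cite{Se,ShZh} and, via
finite-dimensional reduction and classical Smith theory, in \cite{CG};
they are applied to periodic orbits in \cite{CGG,Sh}. For geodesics, it
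was discovered in \cite{OAI} that, once the reversal of loops is taken
into account, the inequality also holds for the number of
\emph{transient} classes, i.e., the cohomology classes of a sublevel set
which do not extend to the entire loop space.

We show that a suitable modification of this number increases
\emph{strictly} from $a/2$ to $a$ whenever $a$ belongs to a certain set
of positive density. Thus it grows like $\log a$. On the other hand, it
is bounded from above in terms of the number of closed geodesics of
length close to $a$.

Our results have two limitations. The linear lower bound holds on
average, and we do not prove that $N(L)\geq cL$ for all large $L$.
Furthermore, for degenerate metrics we obtain only a bound on the rank
of the homology, but not on the number of distinct geodesics.

\subsection{Main results}
\label{sec:results}

\subsubsection{Growth of closed geodesics}
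Throughout the paper, $M=S^n$ with $n\geq 3$ is equipped with a smooth
Riemannian metric. Closed geodesics are non-constant, and we identify
two of them when they differ by the choice of the initial point or the
orientation. We denote by $\ell(x)$ the length of a closed geodesic $x$,
by $\hN(L)$ the number of all closed geodesics with $\ell(x)\leq L$, and
by $N(L)$ the number of prime (i.e., un-iterated) ones. Recall that a
metric is \emph{bumpy} if all of its closed geodesics, including the
iterated ones, are non-degenerate.

\begin{Theorem}[Growth of Closed Geodesics]
  \label{thm:growth}
  For every bumpy Riemannian metric on $S^n$, $n\geq 3$, there exists
  $c>0$ such that
  \[
    \hN(L)\geq c\,L\log L
  \]
  for all sufficiently large $L$.
\end{Theorem}

A prime geodesic $x$ has $\lfloor L/\ell(x)\rfloor$ iterates of length
at most $L$. Therefore,
\begin{equation}
  \label{eq:sum}
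  \frac{\hN(L)}{L}\leq
  \sum_{\substack{x\text{ prime}\\ \ell(x)\leq L}}\frac{1}{\ell(x)}
  =\frac{N(L)}{L}+\int_0^L\frac{N(t)}{t^2}\,dt ,
\end{equation}
and we arrive at the following statement about prime geodesics.

\begin{Corollary}
  \label{cor:linear}
  In the setting of Theorem \ref{thm:growth}, the sum in \eqref{eq:sum}
  is at least $c\log L$ for all large $L$. In particular,
  \[
    \limsup_{L\to\infty}\frac{N(L)}{L}\geq c>0 ,
  \]
  and $N(L)\geq c\,\ell_{\min}\log L$ for all large $L$, where
  $\ell_{\min}$ is the length of a shortest closed geodesic.
\end{Corollary}

\begin{Remark}
  Both results carry over to bumpy metrics on manifolds covered by
  $S^n$. Indeed, the lift of a bumpy metric is bumpy, the projection
  preserves length, and the number of closed geodesics projecting to a
  given one does not exceed the degree of the covering. On the other
  hand, the reversibility of the metric is essential: the Katok examples
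  are bumpy Finsler metrics on $S^n$ with finitely many prime closed
  geodesics; see \cite{Zi:Katok}.
\end{Remark}

\subsubsection{Homology of length windows}
Theorem \ref{thm:growth} is a consequence of a homological statement
which does not require non-degeneracy. Let $\Lambda=H^1(\R/\Z,M)$ be the
free loop space and, for $0<a\leq\infty$, set
\[
  \Lambda^a=\{\gamma\in\Lambda\mid F(\gamma)<a\},\quad\text{where}\quad
  F(\gamma)=\Big(\int_0^1|\dot\gamma|^2\,dt\Big)^{1/2}.
\]
We also let $\Lambda^0=M$ be the set of constant loops. All homology and
cohomology groups are taken with coefficients in $\F=\Z/2\Z$. Set
$d=n-1$. For every $k\geq 1$, the group $\Hm_j(\Lambda,M)$ is
one-dimensional when $j=(2k-1)d$ and when $j=(2k+1)d+1$; see
\cite{Zi:loop} or Section \ref{sec:calc}. These are the lowest and the
highest degrees contributed by the $k$-fold great circles of the round
metric. Denote by $c_k^-$ and, respectively, $c_k^+$ the infimum of the
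levels $a$ for which the map $\Hm_j(\Lambda^a,M)\to\Hm_j(\Lambda,M)$ is
non-zero in that degree.

\begin{Theorem}[Growth of the Window Homology]
  \label{thm:window}
  Assume that a Riemannian metric on $S^n$, $n\geq 3$, satisfies
  $c_2^-<c_2^+$. Then there exist positive constants $D_0$, $c$ and
  $\alpha$ such that, for all large $L$,
  \[
    \dim\Hm_*\big(\Lambda^{a+D_0},\Lambda^a\big)\geq c\log L
  \]
  for all $a\in(0,\,L)$ outside a set of measure at most $L^{1-\alpha}$.
\end{Theorem}

Here and below, $\dim$ stands for the sum of dimensions over all degrees.
The condition $c_2^-<c_2^+$ holds for every bumpy metric; see Lemma
\ref{lemma:width}. It cannot be dropped, since for the round metric the
homology of windows of a fixed width has bounded rank.

\subsubsection{A strict Smith inequality}
\label{sec:strict}
Set $m=n(n+2)$ and consider the spaces
\begin{equation}
  \label{eq:Y}
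  Y^a=\big(\Lambda^a\times S^{2m-1}\big)\big/\,
  \big(\gamma(t),z\big)\sim\big(\gamma(-t),-z\big),
  \qquad 0\leq a\leq\infty .
\end{equation}
They fiber over $\RP^{2m-1}$, and we denote by $w$ the pull-back of the
generator of $\Hm^1(\RP^{2m-1})$. Let $B(a)=\Hm^*(Y^a,Y^0)$, and let
$V(a)\subset B(a)$ be the image of the restriction map
$B(\infty)\to B(a)$. We will see that $w^n$ acts by zero on $V(a)$. For
a finite-dimensional $\F[w]/(w^n)$-module
$P\cong\bigoplus_i\F[w]/(w^{n_i})$, $1\leq n_i\leq n$, set
\[
  \xi(P):=n\dim(P/wP)-\dim P=\sum_i(n-n_i).
\]
Thus $\xi$ is additive under direct sums, $\xi(P)\geq0$, and $\xi(P)=0$
if and only if $P$ is free. When $a$ is a regular value of $F$, the
space $B(a)$ is finite-dimensional and we set
\[
  T(a)=\dim B(a)/V(a)\quad\text{and}\quad \xi(a)=\xi\big(V(a)\big).
\]

\begin{Theorem}[Strict Smith Inequality]
  \label{thm:smith}
  For every Riemannian metric on $S^n$, $n\geq 3$, and every regular
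  value $a>0$, we have $T(a)\geq T(a/2)$. If $T(a)=T(a/2)$, then
  \[
    \xi(a)\geq\xi(a/2),
  \]
  and this inequality is strict when $c_k^-<a<c_k^+$ for some odd $k$.
\end{Theorem}

\subsubsection{Comparison with the proofs of infinitude}
The inequality $T(a)\geq T(a/2)$, with $S^\infty$ in place of
$S^{2m-1}$, is due to \cite{OAI}; see also \cite{CDZ1}. The same is true
of the splitting of the cohomology into the contributions of odd and
even iterates, and of the role of the evaluation class $e$ in Sections
\ref{sec:calc} and \ref{sec:pf-smith}. Our way of counting torsion
summands follows \cite[Prop.\ 2.2]{CDZ2}. We reprove these facts in the
form needed here. The only result of these papers that we use without
proof, apart from standard facts, is the uniform filling theorem
recalled in Section \ref{sec:levels}.

In \cite{CDZ1,OAI}, the contradiction comes from the strictness of the
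inequality just above an isolated critical level. This gives no control
over the measure of the set where the inequality is strict, which is
what a growth estimate requires. There are three new points in our
argument. First, the invariant $\xi$ yields strictness on the entire
interval $(c_k^-,\,c_k^+)$. Second, the loop products of Chas--Sullivan
and Goresky--Hingston show that a definite proportion of these intervals
have length bounded away from zero. Third, replacing $S^\infty$ by a
sphere of finite dimension allows us to bound $T(a)$ by the homology of
a single window, with no assumptions on the number of closed geodesics.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and basic definitions}
\label{sec:conv}
We refer to \cite{Kl} for the Morse theory of the energy $F^2$ on
$\Lambda$. A number $0<a<\infty$ is a \emph{regular value} if it is not
the length of a closed geodesic. If $a$ is regular, then so is $a/2$.

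The involutions
\[
  (r\gamma)(t)=\gamma(-t)\quad\text{and}\quad
  (\tau\gamma)(t)=\gamma(t+1/2)
\]
commute and preserve $F$. Set $R=\langle r\rangle$ and
$G=\langle r,\tau\rangle\cong\Z_2\times\Z_2$. The doubling map
$\gamma(t)\mapsto\gamma(2t)$ is an $R$-equivariant homeomorphism from
$\Lambda^{a/2}$ onto the fixed point set of $\tau$ in $\Lambda^a$.

For $a<\infty$ and a large even integer $J$, the space $\Lambda^a$
admits a $G$-equivariant deformation retraction onto its subspace of
geodesic polygons with vertices at times $i/J$. When $a$ is regular,
this subspace is the interior of a compact $G$-manifold with boundary;
see, e.g., \cite[Sect.\ 3]{OAI}. Hence the cohomology of regular
sublevel sets is finite-dimensional, and classical Smith theory applies
to them. By Sard's theorem for the polygon spaces, almost every $a>0$ is
regular. For small $a>0$, the space $\Lambda^a$ equivariantly
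deformation retracts onto $M$.

Every closed geodesic gives rise to two critical circles, one for each
orientation. When the metric is bumpy, these circles are non-degenerate
and the Morse--Bott inequalities give
\begin{equation}
  \label{eq:morse}
  \dim\Hm_*(\Lambda^b,\Lambda^a)\leq
  4\,\#\{x\mid a\leq\ell(x)<b\},\qquad 0<a<b<\infty ,
\end{equation}
where $x$ ranges over all closed geodesics.

\subsection{Equivariant cohomology}
\label{sec:equiv}
We have $\Hm^*(BG)=\F[w,v]$ and $\Hm^*(BR)=\F[w]$. Here the degree-one
classes $w$ and $v$ are the characters with kernels
$\langle\tau\rangle$ and $R$, respectively. For a pair $Z$ of
$G$-spaces, the Borel cohomology groups fit into two natural Gysin
sequences:
\begin{gather}
  \label{eq:gysin-v}
  \cdots\to\Hm_G^{j-1}(Z)\xrightarrow{\,v\,}\Hm_G^{j}(Z)
  \xrightarrow{\,\pi\,}\Hm_R^{j}(Z)\xrightarrow{\,\tr\,}\Hm_G^{j}(Z)
  \xrightarrow{\,v\,}\cdots,\\
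  \label{eq:gysin-w}
  \cdots\to\Hm_R^{j-1}(Z)\xrightarrow{\,w\,}\Hm_R^{j}(Z)
  \longrightarrow\Hm^{j}(Z)\xrightarrow{\,\tr'\,}\Hm_R^{j}(Z)
  \xrightarrow{\,w\,}\cdots .
\end{gather}
The map $\pi$ is the restriction to the subgroup $R$, and $\tr$ and
$\tr'$ are the transfer maps.

The evaluation map $\gamma\mapsto\gamma(0)$ is $R$-invariant. We denote
by $e\in\Hm^n_R(\Lambda)$ the pull-back of the generator of $\Hm^n(M)$.
Clearly, $e^2=0$. Set
\[
  Q=\F[w,e]/(w^n,e^2).
\]

\subsection{Critical levels and loop products}
\label{sec:levels}
We will use two results about the length filtration. The first part of
the next theorem is \cite[Thm.\ 6.1]{OAI} and the second is the resonance
theorem of Hingston and Rademacher, \cite[Thm.\ 1.1]{HR}. Both are
stated and proved in exactly this form in \cite[Sects.\ 1.6, 2,
3]{CDZ1}.

\begin{Theorem}
  \label{thm:filling}
  For every Riemannian metric on $S^n$, $n\geq3$, there exist positive
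  constants $\lambda$, $C$ and $D$ such that, for all $a>0$ and
  $j\geq0$, the following holds.
  \begin{itemize}
  \item[(F1)] A class in $\Hm_j(\Lambda^a,M)$ which vanishes in
    $\Hm_j(\Lambda,M)$ already vanishes in $\Hm_j(\Lambda^{a+D},M)$.
  \item[(F2)] The map $\Hm_j(\Lambda^a,M)\to\Hm_j(\Lambda,M)$ is zero
    when $a<\lambda j-C$ and onto when $a>\lambda j+C$.
  \end{itemize}
\end{Theorem}

The critical level $\crl(x)$ of a class $x\in\Hm_*(\Lambda)$ is the
infimum of $a$ such that $x$ comes from $\Hm_*(\Lambda^a)$. For a
non-zero class $y\in\Hm^*(\Lambda,M)$, the level $\crl(y)$ is the
infimum of $a$ such that $y$ has non-zero restriction to
$(\Lambda^a,M)$. Since $M$ is a retract of $\Lambda^a$, we have
$\Hm_j(\Lambda^a)=\Hm_j(\Lambda^a,M)$ for $j\neq0,n$. Hence, by duality,
$c_k^\pm$ is the critical level of the generator of both
$\Hm_j(\Lambda)$ and $\Hm^j(\Lambda,M)$ in the corresponding degree $j$.

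The second result is due to Goresky and Hingston; see \cite[Sects.\ 5
and 10]{GH} for (P1), \cite[Sects.\ 13--15]{GH} for (P2), and
\cite[Sect.\ 7]{GH} for (P3).

\begin{Theorem}
  \label{thm:GH}
  The Chas--Sullivan product
  $*\colon\Hm_i(\Lambda)\otimes\Hm_j(\Lambda)\to\Hm_{i+j-n}(\Lambda)$
  and the Goresky--Hingston product
  $\circledast\colon\Hm^i(\Lambda,M)\otimes\Hm^j(\Lambda,M)\to
  \Hm^{i+j+d}(\Lambda,M)$ have the following properties.
  \begin{itemize}
  \item[(P1)] $\crl(x*x')\leq\crl(x)+\crl(x')$ and
    $\crl(y\circledast y')\geq\crl(y)+\crl(y')$.
  \item[(P2)] Let $\Theta\in\Hm_{3d+1}(\Lambda)$ and
    $\Omega\in\Hm^d(\Lambda,M)$ be the generators. Multiplication by
    $\Theta$ is injective on $\Hm_j(\Lambda)$ for $j\neq0,n$, and
    multiplication by $\Omega$ is injective on $\Hm^*(\Lambda,M)$.
  \item[(P3)] If the metric is bumpy and $\crl(x)>0$, then
    $\crl(x^{*j})<j\crl(x)$ for some $j$.
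  \end{itemize}
\end{Theorem}

Set $\delta_k=c_k^+-c_k^-$. The next lemma shows that $\delta_k$ cannot
be small for two consecutive odd values of $k$.

\begin{Lemma}
  \label{lemma:width}
  For all $k\geq1$, we have $\delta_k\geq0$ and
  $\delta_k+\delta_{k+2}\geq\delta_2$. If the metric is bumpy, then
  $\delta_2>0$.
\end{Lemma}

\begin{proof}
  Multiplication by $\Theta$ or by $\Omega$ raises the degree by $2d$.
  By (P2), the powers $\Theta^{*k}$ and $\Omega^{\circledast k}$ are the
  generators in degrees $(2k+1)d+1$ and $(2k-1)d$. Thus their levels are
  $c_k^+$ and $c_k^-$. Multiplying the generators in degrees $(2l-1)d$
  and $(2l+1)d+1$ by these powers and using (P1) and (P2), we obtain
  \begin{equation}
    \label{eq:levels}
    c_l^-+c_k^-\leq c_{l+k}^-\leq c_l^-+c_k^+
    \quad\text{and}\quad
    c_{l+k}^+\geq c_l^++c_k^- .
  \end{equation}
  The first pair of inequalities shows that $\delta_k\geq0$. The last
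  two inequalities give $\delta_{l+k}\geq\delta_l-\delta_k$, and we set
  $l=2$. Finally, when the metric is bumpy, we apply (P3) to
  $\Theta^{*2}$. For some $j$, this yields
  \[
    j\,c_2^-\leq c_{2j}^-\leq c_{2j}^+<j\,c_2^+ . \qedhere
  \]
\end{proof}

\section{$\Z_2$-action on the truncated Borel construction}
\label{sec:action}

\subsection{Definition of the action}
\label{sec:def}
Let $G$ act on $S^{2m-1}$ so that $r$ is the antipodal map and $\tau$ is
the identity. Then $R$ acts freely on $\Lambda^a\times S^{2m-1}$, the
quotient is the space $Y^a$ from \eqref{eq:Y}, and $\tau$ descends to an
involution of $Y^a$. Set
\[
  A(a)=\Hm^*_{\langle\tau\rangle}(Y^a,Y^0).
\]
Thus $A(a)$ and $B(a)$ are the $G$- and $R$-equivariant cohomology of
the pair $(\Lambda^a,M)\times S^{2m-1}$. The former is a module over
$\F[w,v]$, the latter is a module over $\F[w,e]$, and they are related
by the sequence \eqref{eq:gysin-v}.

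Since the antipodal map has no fixed points, a point
$[\gamma,z]\in Y^a$ is fixed by $\tau$ if and only if
$\tau\gamma=\gamma$. Hence the doubling map identifies the fixed point
set of $(Y^a,Y^0)$ with $(Y^{a/2},Y^0)$. Restriction to the fixed point
set is then an $\F[w,v]$-linear map
\begin{equation}
  \label{eq:psi}
  \psi\colon A(a)\to B(a/2)[v],\qquad 0<a\leq\infty ,
\end{equation}
which commutes with the restrictions to smaller values of $a$.

Assume now that $a$ is regular. By \eqref{eq:gysin-v}, the quotient
$A(a)/vA(a)$ is finite-dimensional, and so $A(a)$ is a finitely
generated graded $\F[v]$-module. By the localization theorem (see, e.g.,
\cite[Chap.\ III]{tD}), the map $\psi$ becomes an isomorphism when $v$ is
inverted. Therefore, $\ker\psi$ is the $\F[v]$-torsion submodule of
$A(a)$, and the rank of $A(a)$ is $\dim B(a/2)$. Let $t(a)$ be the number
of cyclic summands of the torsion submodule; equivalently, $t(a)$ is the
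dimension of the kernel of $v$ on $A(a)$. Then \eqref{eq:gysin-v} gives
the Smith inequality together with its error term:
\begin{equation}
  \label{eq:smith}
  \dim B(a)=\dim B(a/2)+2t(a).
\end{equation}

\subsection{Calculation of the cohomology}
\label{sec:calc}
The groups $A(\infty)$ and $B(\infty)$ are independent of the metric. We
begin their description with the equivariant cohomology of the pair
$(\Lambda,M)$; cf.\ \cite{CDZ1,OAI}. Set $\mu_k=(2k-1)d$.

\begin{Lemma}
  \label{lemma:global}
  The cohomology $\Hm^*_R(\Lambda,M)$ is a free $Q$-module with a basis
  $\theta_k$, $k\geq1$, where $\deg\theta_k=\mu_k$. Furthermore:
  \begin{itemize}
  \item[(i)] for even $k$, the classes $\theta_k$ and $e\theta_k$ lie in
    the image of $\pi$;
  \item[(ii)] for odd $k$, we have $\theta_k=\pi(\hth_k)$ with
    $v^{n+1}\hth_k=0$;
  \item[(iii)] $w^m$ acts by zero on $\Hm^*_G(\Lambda,M)$.
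  \end{itemize}
\end{Lemma}

\begin{proof}
  In this proof we use the round metric. Its energy is a $G$-invariant
  Morse--Bott function. The non-constant critical points form the
  manifolds $\Sigma_k$ of $k$-fold great circles
  \[
    \gamma(t)=p\cos(2\pi kt)+q\sin(2\pi kt),
  \]
  where $(p,q)$ is an orthonormal pair in $\R^{n+1}$, and the index of
  $\Sigma_k$ is $\mu_k$; see \cite{Kl,Zi:loop}. The involution $r$ sends
  $(p,q)$ to $(p,-q)$ and $\tau$ sends it to $(-1)^k(p,q)$. Let
  $\Lambda_k$ be a regular sublevel set containing $\Sigma_k$ but not
  $\Sigma_{k+1}$, and let $\Lambda_0=M$. For $\Gamma=R$ or $G$, the Thom
  isomorphism shows that $\Hm^*_\Gamma(\Lambda_k,\Lambda_{k-1})$ is a
  free $\Hm^*_\Gamma(\Sigma_k)$-module on one generator of degree
  $\mu_k$, compatibly with $\pi$ and with the products by $w$, $v$ and
  $e$. In particular, $\Hm^j_\Gamma(\Lambda,\Lambda_k)=0$ for
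  $j<\mu_{k+1}=\mu_k+2d$. Since $n<2d$, the restriction map
  \begin{equation}
    \label{eq:inj}
    \Hm^j_\Gamma(\Lambda,\Lambda_{k-1})\to
    \Hm^j_\Gamma(\Lambda_k,\Lambda_{k-1})
    \quad\text{is injective for } j\leq\mu_k+n
  \end{equation}
  and bijective for $j=\mu_k$. Let
  $\theta_k\in\Hm_R^{\mu_k}(\Lambda,\Lambda_{k-1})$ and
  $\hth_k\in\Hm_G^{\mu_k}(\Lambda,\Lambda_{k-1})$ be the extensions of
  the Thom classes. Then $\pi(\hth_k)=\theta_k$. We keep the same
  notation for the images of these classes in the cohomology of
  $(\Lambda,\Lambda_l)$ with $l<k$.

  The quotient $\Sigma_k/R$ is the projectivized tangent bundle of
  $S^n$. Since the Stiefel--Whitney classes of $S^n$ vanish,
  $\Hm^*_R(\Sigma_k)=Q$. By \eqref{eq:inj}, $w^n\theta_k=0$. Hence
  $Q\theta_k$ restricts isomorphically onto
  $\Hm^*_R(\Lambda_k,\Lambda_{k-1})$, and the exact sequence of the
  triple gives
  \[
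    \Hm^*_R(\Lambda,\Lambda_{k-1})=
    Q\theta_k\oplus\Hm^*_R(\Lambda,\Lambda_k).
  \]
  This proves the first assertion.

  Let $k$ be even. Then $\tau$ acts trivially on $\Sigma_k$ and
  $\Hm^*_G(\Sigma_k)=Q[v]$. Thus, for the pair
  $(\Lambda_k,\Lambda_{k-1})$, the map $\pi$ is onto and $\tr=0$. By
  \eqref{eq:inj}, $\tr(e\theta_k)=0$. Therefore,
  $e\theta_k=\pi(\eta_k)$ for some
  $\eta_k\in\Hm^{\mu_k+n}_G(\Lambda,\Lambda_{k-1})$, which proves (i).

  Let $k$ be odd. Then $G$ acts freely on $\Sigma_k$, and the quotient
  is the manifold of pairs of orthogonal lines $(\R p,\R q)$. The two
  tautological line bundles have Stiefel--Whitney classes $v$ and $v+w$.
  By the projective bundle theorem over $\RP^n$, the ring
  $\Hm^*_G(\Sigma_k)$ is a free $\F[v]/(v^{n+1})$-module with basis
  $1,w,\ldots,w^{n-1}$, and in this ring $w^n=vf$ for a homogeneous
  polynomial $f\in\F[w,v]$. Hence the image of
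  $\pi\colon\Hm^*_G(\Sigma_k)\to Q$ does not contain $e$, and $v^n$ is
  the only non-zero element of degree $n$ annihilated by $v$. It follows
  from \eqref{eq:gysin-v} that $\tr(e\theta_k)=v^n\hth_k$ in the
  cohomology of $(\Lambda_k,\Lambda_{k-1})$ and, by \eqref{eq:inj}, also
  in that of $(\Lambda,\Lambda_{k-1})$. Since $v\circ\tr=0$, we obtain
  (ii).

  It remains to prove (iii). By the above description, the
  $\F[w,v]$-module $\Hm^*_G(\Lambda_k,\Lambda_{k-1})$ is generated by
  the restriction of $\hth_k$ when $k$ is odd, and by the restrictions
  of $\hth_k$ and $\eta_k$ when $k$ is even. Only finitely many $k$
  contribute to a given degree, and therefore
  $\Hm^*_G(\Lambda,\Lambda_l)$ is generated by these classes with $k>l$.
  For odd $k$, we have $w^n\hth_k=vf\hth_k$ by \eqref{eq:inj}, and so
  \[
    w^{n(n+1)}\hth_k=f^{n+1}v^{n+1}\hth_k=0 .
  \]
  For even $k$, we have $w^n\hth_k=0$, again by \eqref{eq:inj}. The
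  class $w^n\eta_k$ restricts to zero on $(\Lambda_k,\Lambda_{k-1})$ and
  hence comes from $\Hm^*_G(\Lambda,\Lambda_k)$. Its degree is
  $\mu_k+2n=\mu_{k+1}+2<\mu_{k+2}$. Thus it is a multiple of
  $\hth_{k+1}$, and $w^{n+n(n+1)}\eta_k=0$. Since $m=n(n+2)$, this
  proves (iii).
\end{proof}

Combining the lemma with \eqref{eq:gysin-w}, we recover the fact that
$\Hm^j(\Lambda,M)$ is one-dimensional for $j=id$, $i\geq1$, and for
$j=id+1$, $i\geq2$, and is zero otherwise. We also see that $\theta_k$
maps to the generator of $\Hm^{(2k-1)d}(\Lambda,M)$, because it is not
divisible by $w$, and that $ew^{n-1}\theta_k$ is the image under $\tr'$
of the generator of $\Hm^{(2k+1)d+1}(\Lambda,M)$, because it is
annihilated by $w$.

In what follows, we also denote by $\theta_k$ the pull-back of this
class to $B(\infty)$, and by $y|_a$ the image of a class
$y\in B(\infty)$ in $B(a)$.

\begin{Proposition}
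  \label{prop:structure}
  The cohomology $B(\infty)$ is a free $Q$-module with at most two basis
  elements in each degree. There is a decomposition into
  $\F[w]$-submodules
  \[
    B(\infty)=E\oplus O\oplus eO
  \]
  with the following properties.
  \begin{itemize}
  \item[(a)] $eE\subset E$ and $E\subset\pi\big(A(\infty)\big)$.
  \item[(b)] $O$ is contained in the image under $\pi$ of the
    $\F[v]$-torsion submodule of $A(\infty)$.
  \item[(c)] Let $k$ be odd. Then $\theta_k\in O$. Moreover, for
    $c_k^-<a<c_k^+$, we have
    \[
      \theta_k|_a\notin wB(a)\quad\text{and}\quad
      ew^{n-1}\theta_k|_a=0 .
    \]
  \end{itemize}
\end{Proposition}

\begin{proof}
  Let $Z=(\Lambda,M)$ and $\Gamma=R$ or $G$. The sphere bundle
  $p\colon Z\times S^{l-1}\to Z$ has equivariant Euler class $w^l$,
  which acts by zero on $\Hm^*_\Gamma(Z)$ when $l\geq m$. For such $l$,
  the Gysin sequence of $p$ reduces to
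  \[
    0\to\Hm^j_\Gamma(Z)\xrightarrow{\,p^*\,}
    \Hm^j_\Gamma(Z\times S^{l-1})\xrightarrow{\,p_!\,}
    \Hm^{j-l+1}_\Gamma(Z)\to0 .
  \]
  The inclusion $\iota\colon S^{m-1}\to S^{2m-1}$ maps the sequence with
  $l=2m$ to the sequence with $l=m$. On the first terms this map is the
  identity. On the last terms it is the multiplication by $w^m$, for the
  equivariant Thom class of $\R^{2m}$ restricts to $w^m$ times that of
  $\R^m$; and hence it is zero. As a consequence,
  $\rho=(p^*)^{-1}\iota^*$ is a well-defined left inverse of $p^*$, and
  \[
    (\rho,p_!)\colon\Hm^j_\Gamma(Z\times S^{2m-1})\to
    \Hm^j_\Gamma(Z)\oplus\Hm^{j-2m+1}_\Gamma(Z)
  \]
  is an isomorphism. These two isomorphisms commute with $\pi$, and they
  are linear over $\F[w,e]$ for $\Gamma=R$ and over $\F[w,v]$ for
  $\Gamma=G$.

  Thus $B(\infty)$ is a free $Q$-module on the classes $\theta_k$ and
  $\theta_k'$ corresponding to $(\theta_k,0)$ and $(0,\theta_k)$. Let
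  $E$ be the $Q$-span of these classes with $k$ even, and let $O$ be the
  $\F[w]$-span of the classes with $k$ odd. Now (a) and (b) follow from
  (i) and (ii) of Lemma \ref{lemma:global}.

  When $a>c_k^-$, the class $\theta_k|_a$ has non-zero restriction to
  the fiber $(\Lambda^a,M)$ of $(Y^a,Y^0)$, while $w$ restricts to zero.
  Hence $\theta_k|_a\notin wB(a)$. When $a<c_k^+$, the generator of
  $\Hm^{(2k+1)d+1}(\Lambda,M)$ vanishes on $(\Lambda^a,M)$. By the
  naturality of $\tr'$, the class $ew^{n-1}\theta_k$ vanishes in
  $\Hm^*_R(\Lambda^a,M)$ and therefore in $B(a)$.
\end{proof}

\subsection{Uniform filling}
\label{sec:filling}
Next we transfer Theorem \ref{thm:filling} to the spaces $Y^a$. This is
the step where it is essential that the sphere in \eqref{eq:Y} is
finite-dimensional.

\begin{Proposition}
  \label{prop:bounds}
  There exist positive constants $D_0$ and $\Xi$ such that
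  \[
    T(a)\leq 2m\,\dim\Hm_*\big(\Lambda^{a+D_0},\Lambda^a\big)
    \quad\text{and}\quad \xi(a)\leq\Xi
  \]
  for every regular value $a$.
\end{Proposition}

\begin{proof}
  We first note two consequences of Theorem \ref{thm:filling}. For
  $a>0$,
  \begin{align}
    \label{eq:zero1}
    \Hm_j(\Lambda^a,M)&\to\Hm_j(\Lambda^{a+D},M)
    &&\text{is zero if } a<\lambda j-C,\\
    \label{eq:zero2}
    \Hm_j(\Lambda,\Lambda^a)&\to\Hm_j(\Lambda,\Lambda^{a+D})
    &&\text{is zero if } a>\lambda j+C.
  \end{align}
  The first one is immediate from (F1) and (F2). For the second one, the
  boundary of a class from $\Hm_j(\Lambda,\Lambda^a)$ vanishes in
  $\Hm_{j-1}(\Lambda^{a+D},M)$ by (F1), and the boundary map
  $\Hm_j(\Lambda,\Lambda^{a+D})\to\Hm_{j-1}(\Lambda^{a+D},M)$ is
  injective by (F2).

  For $0\leq a\leq b\leq\infty$, the pair $(Y^b,Y^a)$ is a bundle over
  $\RP^{2m-1}$ with fiber $(\Lambda^b,\Lambda^a)$. The standard cell
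  decomposition of the base induces on $\Hm_j(Y^b,Y^a)$ a filtration
  with $2m$ successive quotients. They are subquotients of the groups
  $\Hm_{j-i}(\Lambda^b,\Lambda^a)$, $0\leq i<2m$, naturally in $a$ and
  $b$. An inclusion of pairs which induces zero on all these groups
  lowers the filtration, and a composition of $2m$ such inclusions
  induces zero. Set
  \[
    D_1=2mD\quad\text{and}\quad C_1=C+2m\lambda+D_1 .
  \]
  Applying \eqref{eq:zero1} and \eqref{eq:zero2} at the levels
  $a,\,a+D,\ldots,a+(2m-1)D$, we see that
  \begin{align}
    \label{eq:zero3}
    \Hm_j(Y^a,Y^0)&\to\Hm_j(Y^{a+D_1},Y^0)
    &&\text{is zero if } a<\lambda j-C_1,\\
    \label{eq:zero4}
    \Hm_j(Y^\infty,Y^a)&\to\Hm_j(Y^\infty,Y^{a+D_1})
    &&\text{is zero if } a>\lambda j+C.
  \end{align}

  Let $D_0=2C_1+\lambda+D_1$. We claim that a class
  $x\in\Hm_j(Y^a,Y^0)$ vanishing in $\Hm_j(Y^\infty,Y^0)$ already
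  vanishes in $\Hm_j(Y^{a+D_0},Y^0)$. For $a<\lambda j-C_1$, this
  follows from \eqref{eq:zero3}. Otherwise, the level
  $a'=a+2C_1+\lambda$ exceeds $\lambda(j+1)+C$. The image of $x$ in
  $\Hm_j(Y^{a'},Y^0)$ is the boundary of a class in
  $\Hm_{j+1}(Y^\infty,Y^{a'})$, and the claim follows from
  \eqref{eq:zero4}. By duality, $T(a)$ is the total dimension of the
  space of such classes $x$. The exact sequence of the triple
  $(Y^{a+D_0},Y^a,Y^0)$ and the above filtration now give
  \[
    T(a)\leq\dim\Hm_*\big(Y^{a+D_0},Y^a\big)
    \leq2m\,\dim\Hm_*\big(\Lambda^{a+D_0},\Lambda^a\big).
  \]

  Let us turn to $\xi(a)$. By \eqref{eq:zero3}, the restriction
  $B(\infty)\to B(a)$ is zero in degree $j$ when $a<\lambda j-C_1$. When
  $a>\lambda j+C_1$, the map $\Hm_j(Y^\infty,Y^0)\to\Hm_j(Y^\infty,Y^a)$
  is zero by \eqref{eq:zero4} applied at the level $a-D_1$, and hence
  the restriction is injective in degree $j$. By Proposition
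  \ref{prop:structure}, $B(\infty)$ has a homogeneous basis over
  $\F[w]/(w^n)$ with at most four elements in each degree. Let $b_+$ be
  the number of basis elements whose degree $j$ satisfies
  $\lambda j-C_1\leq a$, and let $b_-$ be the number of those with
  $\lambda(j+n)+C_1<a$. Then
  \[
    \dim V(a)/wV(a)\leq b_+\quad\text{and}\quad\dim V(a)\geq n\,b_- .
  \]
  Therefore, $\xi(a)\leq n(b_+-b_-)\leq 4n\,(2C_1/\lambda+n+1)=:\Xi$.
\end{proof}

\section{Smith theory -- Proofs of Theorems \ref{thm:growth},
  \ref{thm:window} and \ref{thm:smith}}
\label{sec:proofs}

\subsection{The doubling step -- Proof of Theorem \ref{thm:smith}}
\label{sec:pf-smith}
Fix a regular value $a$. Denote by $V_E$ and $V_O$ the images in $B(a)$
of the submodules $E$ and $O$ from Proposition \ref{prop:structure}.
Thus
\[
  V(a)=V_E+V_O+eV_O .
\]
Let $W$ be the image of $A(\infty)$ in $A(a)$, let $W'\subset W$ be its
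$\F[v]$-torsion submodule, and set $\bW=W/W'$. These are
$\F[w,v]$-modules, finitely generated over $\F[v]$, and $\bW$ is free
over $\F[v]$. Denote its rank by $s$. By Proposition
\ref{prop:structure},
\begin{equation}
  \label{eq:incl}
  V_O\subset\pi(W')\quad\text{and}\quad
  V_E+V_O\subset\pi(W)\subset V(a).
\end{equation}

The map $\psi$ from \eqref{eq:psi} commutes with restrictions, and its
kernel is the torsion submodule. Hence it induces an $\F[w,v]$-linear
embedding
\begin{equation}
  \label{eq:embed}
  \bW\hookrightarrow V(a/2)[v],
\end{equation}
and so $s\leq\dim V(a/2)$. Since $\pi\circ v=0$, the map $\pi$ induces
$\F[w]$-linear surjections
\begin{equation}
  \label{eq:onto}
  \bW/v\bW\to\pi(W)/\pi(W')\quad\text{and}\quad W'/vW'\to\pi(W').
\end{equation}
The space $W'$ is finite-dimensional, and therefore
$\dim W'/vW'=\dim\ker(v|_{W'})\leq t(a)$. Combining these facts with
\eqref{eq:incl}, we obtain
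\begin{equation}
  \label{eq:chain}
  \begin{aligned}
    \dim V(a)&\leq\dim\pi(W)+\dim eV_O\\
             &\leq s+\dim\pi(W')+\dim V_O\\
             &\leq s+2\dim\pi(W')\\
             &\leq\dim V(a/2)+2t(a).
  \end{aligned}
\end{equation}
Subtracting this from \eqref{eq:smith}, we conclude that
$T(a)\geq T(a/2)$.

Assume now that $T(a)=T(a/2)$. Then all inequalities in
\eqref{eq:chain} are equalities. Reading them in order, we see that
\begin{itemize}
\item[(E1)] $\pi(W)\cap eV_O=0$;
\item[(E2)] the first map in \eqref{eq:onto} is an isomorphism, and the
  multiplication by $e$ is injective on $V_O$;
\item[(E3)] $V_O=\pi(W')$;
\item[(E4)] $s=\dim V(a/2)$.
\end{itemize}
Let $y\in V_E\cap V_O$. Since $eE\subset E$, the class $ey$ lies in
$V_E\cap eV_O$. Hence $ey=0$ by (E1), and $y=0$ by (E2). Together with
(E1) and \eqref{eq:incl}, this shows that
\[
  \pi(W)=V_E\oplus V_O\quad\text{and}\quad
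  V(a)=V_E\oplus V_O\oplus eV_O
\]
as $\F[w]$-modules, where $eV_O\cong V_O$. In particular,
\begin{equation}
  \label{eq:xi-sum}
  \xi(a)=\xi(V_E)+2\xi(V_O).
\end{equation}

Next we compare $V_E$ with $V(a/2)$. By (E2) and (E3), there is an
isomorphism of $\F[w]$-modules $V_E\cong\bW/v\bW$. Thus, by (E4),
\[
  \dim V_E=\dim V(a/2).
\]
Again by (E4), the embedding \eqref{eq:embed} becomes an isomorphism
over the field $\F(v)$. Hence the $\F[v]$-module $\bW/w\bW$ has rank
$\dim V(a/2)/wV(a/2)$. The reduction modulo $v$ of a finitely generated
$\F[v]$-module has dimension no less than the rank, and so
\[
  \dim V_E/wV_E=\dim\bW/(v\bW+w\bW)\geq\dim V(a/2)/wV(a/2).
\]
It follows that $\xi(V_E)\geq\xi(a/2)$, and \eqref{eq:xi-sum} gives
\begin{equation}
  \label{eq:xi}
  \xi(a)\geq\xi(a/2)+2\xi(V_O)\geq\xi(a/2).
\end{equation}

Finally, assume in addition that $c_k^-<a<c_k^+$ for some odd $k$, and
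set $y=\theta_k|_a$. By Proposition \ref{prop:structure}(c), we have
$y\in V_O\setminus wV_O$ and $ew^{n-1}y=0$. By (E2), $w^{n-1}y=0$. In a
free $\F[w]/(w^n)$-module the kernel of $w^{n-1}$ coincides with the
image of $w$. Therefore, $V_O$ is not free, i.e., $\xi(V_O)>0$, and
\eqref{eq:xi} shows that $\xi(a)>\xi(a/2)$. \qed

\subsection{Iterating the doubling step}
\label{sec:pf-growth}

\begin{proof}[Proof of Theorem \ref{thm:window}]
  Let $D_0$ and $\Xi$ be as in Proposition \ref{prop:bounds}. Set
  \[
    U=\bigcup_{k\text{ odd}}\big(c_k^-,\,c_k^+\big)
    \quad\text{and}\quad
    \Phi(a)=(\Xi+1)\,T(a)+\xi(a)\geq0 .
  \]
  For every regular value $a$, we have $\Phi(a)\geq\Phi(a/2)$, and
  $\Phi(a)\geq\Phi(a/2)+1$ when $a\in U$. Indeed, if $T(a)>T(a/2)$, then
  $\Phi$ increases by at least one because $0\leq\xi\leq\Xi$. Otherwise,
  both assertions follow from Theorem \ref{thm:smith}. Hence
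  \[
    \Phi(a)\geq\nu(a):=\#\big\{j\geq0\mid 2^{-j}a\in U\big\},
  \]
  and Proposition \ref{prop:bounds} gives
  \begin{equation}
    \label{eq:nu}
    \dim\Hm_*\big(\Lambda^{a+D_0},\Lambda^a\big)\geq
    \frac{\nu(a)-\Xi}{2m(\Xi+1)}
  \end{equation}
  for all regular values $a$, and thus for almost all $a$. It remains to
  bound $\nu(a)$ from below.

  Set $h=\delta_2/4>0$. By Lemma \ref{lemma:width}, for every odd $k$,
  at least one of the intervals $(c_k^-,\,c_k^+)$ and
  $(c_{k+2}^-,\,c_{k+2}^+)$ has length no less than $2h$. By (F2), the
  differences $c_k^\pm-2\lambda dk$ are bounded. Therefore, we can pick
  a power of two $q\geq2$ so large that every interval of length $qh$ in
  $[0,\,\infty)$ contains an open interval of length $2h$ lying in $U$.

  Let us call the intervals $\big[lhq^i,\,(l+1)hq^i\big)$,
  $l=0,1,\ldots$, the \emph{cells of order} $i$. Every cell of order
  $i+1$ is the union of $q$ cells of order $i$. By the choice of $q$,
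  after rescaling by $q^i$, at least one of these $q$ cells is contained
  in $q^iU$. In every cell of order $i+1$, we mark exactly one such
  cell. Since $q$ is a power of two, $\nu(a)$ is no less than the number
  of orders $i$ for which $a$ lies in a marked cell of order $i$.

  Given a large $L$, let $I$ be the integer with
  $hq^{I-1}<L\leq hq^{I}$, and let $a$ be uniformly distributed in
  $[0,\,hq^I)$. Conditionally on the cell of order $i+1$ containing $a$,
  the probability that $a$ lies in a marked cell of order $i$ is $1/q$.
  Thus these events, for $i=0,\ldots,I-1$, are independent and have
  probability $1/q$. By the Chernoff bound, $\nu(a)\geq I/(2q)$ outside
  a subset of $[0,\,hq^I)$ of measure at most
  \[
    hq^I\exp\big(-I/(8q)\big)\leq qL\,(L/h)^{-1/(8q\log q)} .
  \]
  Since $I\geq\log(L/h)/\log q$, the theorem follows from \eqref{eq:nu},
  with any positive $\alpha<1/(8q\log q)$.
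\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
  By Lemma \ref{lemma:width}, a bumpy metric satisfies the hypothesis of
  Theorem \ref{thm:window}. A closed geodesic $x$ has
  $a\leq\ell(x)<a+D_0$ only for $a$ in an interval of length $D_0$.
  Hence, by \eqref{eq:morse} and Theorem \ref{thm:window},
  \[
    4D_0\,\hN(L+D_0)\geq
    4\int_0^L\#\{x\mid a\leq\ell(x)<a+D_0\}\,da
    \geq c\,\big(L-L^{1-\alpha}\big)\log L
  \]
  for all large $L$. This proves the theorem, with a smaller value of
  $c$.
\end{proof}

\begin{Remark}
  Non-degeneracy has been used only twice: to show that $\delta_2>0$ and
  in the inequality \eqref{eq:morse}. Thus Theorem \ref{thm:growth} also
  holds for any metric with $c_2^-<c_2^+$ whose closed geodesics are
  isolated and have local homology of uniformly bounded rank. In
  general, the local homology of degenerate geodesics can have
  arbitrarily large rank, and for this reason our argument gives no
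  growth rate for an arbitrary metric.
\end{Remark}

\begin{Remark}
  We do not expect the linear rate to be optimal. By analogy with the
  case of $S^2$, \cite{Al}, it is natural to ask whether $N(L)$ grows at
  least quadratically. To prove this along the same lines, one would
  need $T(a)$ to be roughly twice as large as $T(a/2)$, while Theorem
  \ref{thm:smith} provides only an additive gain.
\end{Remark}

\end{document}
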